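# Polar representations of rank at least three come from graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dadok proved that every polar representation of a compact connected group has the orbits of the isotropy representation of a symmetric space. We prove the complex analogue in higher rank. A polar representation of a connected complex reductive group whose Weyl group is irreducible of rank at least three has the same closed orbits as a θ-representation of Vinberg. The bound three is sharp. The proof uses no classification: it constructs the graded Lie algebra from the representation. We also prove a conjecture of Dadok and Kac on the Weyl group. Finally, we prove the symplectic Chevalley restriction conjecture of Bulois, Lehn, Lehn and Terpereau up to normalization in general, and completely when the Weyl group has no irreducible factor of rank two or three.

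## 1. Introduction

Let $G$ be a connected complex reductive group and $V$ a finite-dimensional $G$-module. Following Dadok and Kac [DK], $V$ is *polar* if there is a vector $v$ with closed orbit such that
$$\mathfrak c=\{x\in V:\ \mathfrak gx\subset \mathfrak gv\}$$
has dimension $\dim V/\!/G$. Then $\mathfrak c$ is called a *Cartan subspace*. The *Weyl group* $W=N_G(\mathfrak c)/Z_G(\mathfrak c)$ is a finite complex reflection group, and $V/\!/G=\mathfrak c/W$.

The model examples are Vinberg's *θ-representations* $(S_0,\mathfrak s_1)$ [V]. Here $\mathfrak s=\bigoplus_{j\in\mathbb Z/m}\mathfrak s_j$ is a graded semisimple Lie algebra, $m\ge1$, and $S_0\subset\operatorname{Aut}\mathfrak s$ is the connected group with Lie algebra $\mathfrak s_0$. A basic question is how far polar representations go beyond these examples.

**Previous results.** For compact groups, equivalently for orthogonal $V$, Dadok [D] showed by classification that all polar representations come from symmetric spaces, up to orbit equivalence; see also [GG1]. Eschenburg and Heintze [EH] gave a conceptual proof in cohomogeneity at least three. Without orthogonality, polar representations have been classified in three cases:

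- for simple $G$, by Dadok and Kac [DK];
- for irreducible representations of semisimple groups, by Littelmann [Li];
- for symplectic $V$, by Geatti and Gorodski [GG2].

These lists contain representations that are not θ-representations. Our main theorem shows that there are no exceptions in higher rank, up to equality of closed orbits. It needs no irreducibility or stability assumption on $V$, and no invariant bilinear form.

**Theorem A.** *Let $(G,V)$ be polar. Suppose that $W$ acts irreducibly on $\mathfrak c$ and that $\dim\mathfrak c\geq3$. Then there are a $\mathbb Z/m$-graded simple Lie algebra $\mathfrak s$, a homomorphism $G\to S_0$, and an isomorphism of $G$-modules $V\cong\mathfrak s_1\oplus V'$, such that the closed $G$-orbits in $V$ are exactly the closed $S_0$-orbits in $\mathfrak s_1$.*

The summand $V'$ is zero if $V$ is irreducible, or if $V$ is stable (generic orbits are closed).

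An arbitrary polar representation contains a canonical submodule $V^G\oplus V_1\oplus\dots\oplus V_s$, with one polar *factor* $V_j$ for each irreducible factor of $W$. Its closed orbits are the products of closed orbits in these summands (Proposition 2.3). Theorem A therefore describes every factor of rank at least three of every polar representation.

**The theorem fails in rank two.** The spin representation $(\mathrm{Spin}_{13},\mathbb C^{64})$ is polar of rank two and is not a θ-representation [DK, GG2]. Its Weyl group is irreducible by Proposition 2.3. By [Dy], the larger connected subgroups of $\mathrm{SL}_{64}$ are $\mathrm{Spin}_{14}$, $\mathrm{Sp}_{64}$ and $\mathrm{SL}_{64}$. Their quotients have dimension at most one, so none has the same closed orbits. We do not classify the rank-two exceptions.

The Weyl groups of θ-representations are known, and θ-representations have Kostant sections [V, Le1, Le2, RLYG]. This gives the following consequence.

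**Corollary B.** *The irreducible reflection groups of rank $n\ge3$ that are Weyl groups of polar representations are exactly the Weyl groups of irreducible root systems, the groups $G(d,1,n)$ and $G(2d,2,n)$ with $d\geq2$, and $G_{25},G_{26},G_{31},G_{32}$. Every representation as in Theorem A contains an affine subspace mapping isomorphically onto $V/\!/G$.*

Along the way we prove, in every rank, that $W$ is generated by the Weyl groups of the rank-one slices (Proposition 2.2). This is Conjecture 2 of [DK, p. 521]. It is a standing hypothesis in [GVX], and a weaker form for θ-representations is proved in [AS].

**Symplectic reduction.** Let $\mu:V\oplus V^*\to\mathfrak g^*$ be the moment map. Bulois, Lehn, Lehn and Terpereau [BLLT, §3] construct a dual Cartan subspace $\mathfrak c^\vee\subset V^*$ and a finite injective Poisson morphism
$$r:(\mathfrak c\oplus\mathfrak c^\vee)/W\longrightarrow(\mu^{-1}(0)/\!/G)_{\rm red}.$$
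They conjecture that $r$ is an isomorphism when $V$ is *visible*, that is, when its null cone has finitely many orbits.

The conjecture was known for adjoint representations [J], symmetric spaces [Te], cyclic quivers [CB] and tori [Bu]. It was also known for stable locally free representations, θ-representations of rank at most one, and some further examples [BLLT].

**Theorem C.** *Let $(G,V)$ be polar.*

*(a) If $V$ is visible, then $r$ is bijective. Hence it is the normalization map.*

*(b) Suppose that no factor of $V$ has rank two, and that no factor of rank three comes from $E_7$ or $E_8$. Then the restriction map $\mathbb C[V\oplus V^*]^G\to\mathbb C[\mathfrak c\oplus\mathfrak c^\vee]^W$ is surjective.*

*Consequently the conjecture holds for all visible $V$ as in (b). In particular, it holds whenever $W$ is irreducible of rank at least four.*

The proof of (b) also covers rank-two factors that are θ-representations of classical type, triality excluded. We do not settle the remaining cases of ranks two and three.

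**Method.** A polar representation has roots, but they are defined only up to scalars. We keep all scalar multiples at once, placing a copy of each root space at every nonzero point of its root line. This gives an infinite-dimensional space with a partially defined bracket. In rank at least three the bracket extends to a Lie algebra, which is essentially a direct sum of finite-dimensional simple ideals. The scaling action of $\mathbb C^\times$ permutes these ideals. Any one of them is $\mathfrak s$, and its stabilizer in $\mathbb C^\times$ provides the grading.

The use of shape operators of singular orbits is inspired by [EH] and by Olmos's proof [O] of Thorbergsson's theorem on isoparametric submanifolds.

## 2. Roots and factors

Replace $G$ by its image in $\mathrm{GL}(V)$. Fix a Hermitian inner product invariant under a maximal compact subgroup, so that $\mathfrak g$ is stable under the adjoint $\xi\mapsto\xi^\dagger$. We use the following facts from [DK, §2].

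- **(DK1)** All Cartan subspaces are conjugate. After conjugating $\mathfrak c$, we have $\langle\mathfrak g\mathfrak c,\mathfrak c\rangle=0$, and $W$ is a unitary reflection group on $\mathfrak c$.
- **(DK2)** An orbit is closed if and only if it meets $\mathfrak c$. Restriction is an isomorphism $\mathbb C[V]^G\cong\mathbb C[\mathfrak c]^W$.
- **(DK3)** For $a\in\mathfrak c$, the slice representation of $G_a^0$ on $N_a=(\mathfrak ga)^\perp$ is polar, with Cartan subspace $\mathfrak c$.

Put $\mathfrak m=\{\xi\in\mathfrak g:\xi\mathfrak c=0\}$ and $U=(\mathfrak c\oplus\mathfrak g\mathfrak c)^\perp$. The next lemma is the root decomposition of [DK, Theorem 2.12], in the form we need.

**Lemma 2.1.** *There are a finite set of lines $\ell\subset\mathfrak c^*$, called root lines, a decomposition $\mathfrak g/\mathfrak m=\bigoplus\mathfrak q_\ell$, and an orthogonal decomposition $\mathfrak g\mathfrak c=\bigoplus E_\ell$, with the following property. For $0\ne\alpha\in\ell$ there is an isomorphism $\iota_\alpha:\mathfrak q_\ell\to E_\ell$ such that*
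$$\xi a=\alpha(a)\,\iota_\alpha(\xi)\qquad(\xi\in\mathfrak q_\ell,\ a\in\mathfrak c).$$
*Every stabilizer $\mathfrak g_a$, $a\in\mathfrak c$, is $\dagger$-stable.*

*Proof.* For $a,b\in\mathfrak c$, the equation $\langle[\eta^\dagger,\xi]a,b\rangle=0$ reads
$$\langle\xi a,\eta b\rangle=\langle\eta^\dagger a,\xi^\dagger b\rangle.$$
It shows first that $\mathfrak g_a$ is $\dagger$-stable, and then that $\mathfrak g_a\mathfrak c\perp\mathfrak ga$. Since $\mathfrak gv=\mathfrak g\mathfrak c$, we get $\mathfrak g_v=\mathfrak m$.

Define $T_a\in\operatorname{End}(\mathfrak g\mathfrak c)$ by $T_a(\xi v)=\xi a$. Its kernel $\mathfrak g_av$ is orthogonal to its image $\mathfrak ga$. The same holds for $T_a-t=T_{a-tv}$ for every scalar $t$, so $T_a$ is normal. Polarizing gives $[T_a,T_b^\dagger]=0$, and hence $[T_a,T_b]=0$.

Let the $E_\ell$ be the joint eigenspaces. The eigenvalues are linear forms taking the value $1$ at $v$, so they span distinct lines $\ell$. Take $\mathfrak q_\ell=\{\xi:\xi v\in E_\ell\}/\mathfrak m$. ∎

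For a subspace $P\subset\mathfrak c^*$, let $\ker P\subset\mathfrak c$ be its annihilator. Define $\mathfrak g_P$ and $N_P$ by
$$\mathfrak g_P/\mathfrak m=\bigoplus_{\ell\subset P}\mathfrak q_\ell,\qquad N_P=\mathfrak c\oplus U\oplus\bigoplus_{\ell\subset P}E_\ell .$$
These equal $\mathfrak g_a$ and $N_a$ for generic $a\in\ker P$. In particular, $\mathfrak g_P$ is a $\dagger$-stable subalgebra preserving $N_P$.

For a root line $\ell$, let $G_\ell$ be the connected group with Lie algebra $\mathfrak g_\ell$. Let $W_\ell\subset W$ be the Weyl group of $(G_\ell,N_\ell)$.

**Proposition 2.2.** *The reflecting hyperplanes of $W$ are exactly the hyperplanes $\ker\ell$, and $W_\ell$ is the full pointwise stabilizer of $\ker\ell$ in $W$. In particular, the $W_\ell$ generate $W$.*

*Proof.* The group $W_\ell$ fixes $\ker\ell$ pointwise. If it were trivial, $N_\ell$ would have $\dim\mathfrak c$ independent linear invariants, and hence a fixed subspace of that dimension. By (DK2) this subspace would be $\mathfrak c$, contradicting $\mathfrak g_\ell\mathfrak c\neq0$. So $\ker\ell$ is a reflecting hyperplane.

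Now let $H$ be any reflecting hyperplane, with pointwise stabilizer of order $e$. Take $a\in H$ generic. The Weyl group of $(G_a^0,N_a)$ fixes $H$ pointwise, so its order $e_0$ divides $e$.

Let $\delta$ be the irreducible element of $\mathbb C[V]^G$ defining the image of $H$ in $\mathfrak c/W$. Near $a$, the divisor of $\delta|_{\mathfrak c}$ is $eH$. By (DK2) for the slice, $\delta|_{N_a}=u\,\delta_0^{e/e_0}$ for polynomials $u,\delta_0$ with $u(a)\neq0$.

The null cone meets $\mathfrak c$ only in $0$, so all fibres of $V\to V/\!/G$ have codimension at least $\dim\mathfrak c$. Hence every component of $\{\delta=0\}\subset V$ maps onto the image of $H$. Being closed and $G$-stable, it contains $a$. Since $G\times N_a\to V$ is smooth at $(1,a)$, the multiplicity of every component is divisible by $e/e_0$.

Thus $\delta=f^{e/e_0}$ for a polynomial $f$, which is invariant because $G$ is connected. Therefore $e_0=e>1$. In particular $\mathfrak g_a\ne\mathfrak m$, so $H=\ker\ell$ for some $\ell$. ∎

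Write $W=W_1\times\dots\times W_s$ and $\mathfrak c=\mathfrak c_0\oplus\mathfrak c_1\oplus\dots\oplus\mathfrak c_s$, where $\mathfrak c_0=\mathfrak c^W$ and $W_j$ is irreducible on $\mathfrak c_j$. Let $V_j$ be the submodule generated by $\mathfrak c_j$. By Proposition 2.2, $V_0=\mathfrak c_0=V^G$. The $V_j$ with $j\geq1$ are the *factors* of $V$, and the *rank* of $V_j$ is $\dim\mathfrak c_j$.

**Proposition 2.3.**

*(i) The $V_j$ are mutually orthogonal. The closed orbits in $V$ are the products $\prod_j Ga_j$ with $a_j\in\mathfrak c_j$. Each factor $V_j$ is polar, with Cartan subspace $\mathfrak c_j$ and Weyl group $W_j$.*

*(ii) Let $F$ be a finite-dimensional $\mathfrak g$-module and let $\psi:V_j\to\operatorname{End}F$ be linear and equivariant, with $j\geq1$. If some $\psi(x)$ is not nilpotent, then $\psi$ is injective.*

*Proof.* (i) Let $P=\mathfrak c_j^*$ and $P'=\bigoplus_{i\ne j}\mathfrak c_i^*$. Proposition 2.2 gives $\mathfrak g=\mathfrak g_P+\mathfrak g_{P'}$. Since $\mathfrak g_{P'}$ kills $\mathfrak c_j$, the Poincaré–Birkhoff–Witt theorem gives $V_j=\mathcal U(\mathfrak g_P)\mathfrak c_j$.

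For $i\neq j$, the $\dagger$-stable algebra $\mathfrak g_P$ kills $\mathfrak c_i$. So $V_j\perp\mathfrak c_i$, and hence $V_j\perp V_i$. It follows that $V_j\cap\mathfrak c=\mathfrak c_j$ and $\mathbb C[V_j]^G\cong\mathbb C[\mathfrak c_j]^{W_j}$. Since $\mathfrak ga=\mathfrak g\mathfrak c_j$ for generic $a\in\mathfrak c_j$, the last assertion follows.

For $a=\sum a_j$, the closed orbit $Ga$ lies in the irreducible variety $\prod Ga_j$. They have the same dimension by Lemma 2.1, so they are equal.

(ii) An invariant complement $Y$ of $\ker\psi$ carries a nonconstant invariant $\operatorname{tr}\psi(x)^k$. So $Y$ contains a nonzero closed orbit. Then $Y\cap\mathfrak c_j$ is nonzero and $W$-stable, hence equal to $\mathfrak c_j$. Thus $Y=V_j$. ∎

## 3. A partial bracket

In Sections 3–5, $W$ is irreducible and $\dim\mathfrak c\ge3$. The latter assumption says that every plane in $\mathfrak c^*$ is a proper subspace.

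For $0\neq\alpha\in\mathfrak c^*$, let $L_\alpha$ be a copy of $\mathfrak q_{\mathbb C\alpha}$, with the inner product that makes $\iota_\alpha$ an isometry. Put $L_\alpha=0$ if $\mathbb C\alpha$ is not a root line. Elements of $L_\alpha$ have *degree* $\alpha$. For $\xi\in\mathfrak g$, let $\xi_\alpha\in L_\alpha$ be its $\mathfrak q_{\mathbb C\alpha}$-component.

For a subspace $P\subset\mathfrak c^*$ and a point $a\in\mathfrak c$, form the orthogonal sums
$$L^\times=\bigoplus_{\alpha\neq0}L_\alpha,\qquad L^P=\bigoplus_{\alpha\notin P}L_\alpha,\qquad L(a)=\bigoplus_{\alpha(a)=1}L_\alpha .$$
Then $L^P=\sum_{a\in\ker P}L(a)$. The maps $\iota_\alpha$ identify $L(a)$ isometrically with $\mathfrak ga$, so that $\eta a$ corresponds to $\sum_{\alpha(a)=1}\eta_\alpha$.

Let $\ell$ be a root line, $0\neq\alpha\in\ell$ and $\beta\notin\ell$. For $\xi\in\mathfrak g_\ell$ and $\eta\in\mathfrak g_{\mathbb C\beta}$, define
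$$[\xi_\alpha,\eta_\beta]=[\xi,\eta]_{\alpha+\beta},\qquad D(\xi)\eta_\beta=[\xi,\eta]_\beta .$$
These are well defined because $\mathfrak m$ normalizes every $\mathfrak g_\ell$. We obtain an antisymmetric bracket between elements of linearly independent degrees, and operators $\operatorname{ad}\xi_\alpha$ and $D(\xi)$ on $L^\ell$.

Let $a\in\ker\ell$. We have $\xi\eta a=[\xi,\eta]a$ and $[\xi,\eta]\in\mathfrak g_{\ell+\mathbb C\beta}$. So $\xi\in\mathfrak g_\ell$ acts on $L(a)=\mathfrak ga$ as
$$\xi=D(\xi)+\sum_{0\neq\alpha\in\ell}\operatorname{ad}\xi_\alpha .\tag{1}$$
This is the decomposition of the operator $\xi$ into homogeneous components.

For $x\in N_a$, define the *shape operator* $A^a_x\in\operatorname{End}(\mathfrak ga)$ by
$$A^a_x(\eta a)=\operatorname{pr}_{\mathfrak ga}(\eta x).$$
It is well defined because $\mathfrak g_aN_a\subset N_a$, and $[\xi,A^a_x]=A^a_{\xi x}$ for $\xi\in\mathfrak g_a$. For $b\in\mathfrak c$, the operator $A^a_b$ acts on $L_\beta\subset L(a)$ by the scalar $\beta(b)$. Hence, by (1),
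$$A^a_{\xi b}=-\sum_{0\neq\alpha\in\ell}\alpha(b)\operatorname{ad}\xi_\alpha\qquad(\xi\in\mathfrak g_\ell,\ a\in\ker\ell).\tag{2}$$

Finally, $t\in\mathbb C^\times$ acts on $L^\times$ by $\tau_t(\xi_\alpha)=\xi_{\alpha/t}$. This action preserves the partial bracket.

**Lemma 3.1.** *Let $\ell$ be a root line, $\xi\in\mathfrak g_\ell$ and $0\neq\alpha\in\ell$. Let $P$ be a proper subspace of $\mathfrak c^*$ containing $\ell$.*

*(i) Let $X$ be $D(\xi)$ or $\operatorname{ad}\xi_\alpha$. If the degrees of $y$ and $z$ are linearly independent modulo $\ell$, then*
$$X[y,z]=[Xy,z]+[y,Xz].\tag{3}$$

*(ii) Put $(\xi_\alpha)^\dagger=(\xi^\dagger)_{-\alpha}$. On $L^\ell$, the adjoint of $\operatorname{ad}\xi_\alpha$ is $\operatorname{ad}\big((\xi_\alpha)^\dagger\big)$.*

*(iii) If $x\in L_\alpha$ and $[x,L^P]=0$, then $x=0$.*

*(iv) $L_\alpha=\sum_{\beta\notin P}[L_\beta,L_{\alpha-\beta}]$.*

*Proof.* (i) Write $y=\eta_\beta$ with $\eta\in\mathfrak g_{\mathbb C\beta}$. Choose $a\in\ker(\ell+\mathbb C\beta)$ with $z\in L(a)$. On $L(a)$, the commutator of the operators $\xi$ and $\eta$ is the operator $[\xi,\eta]$. The homogeneous components of $\xi$ have degrees in $\ell$, and those of $\eta$ have degrees in the different line $\mathbb C\beta$. Comparing components of degrees $\beta$ and $\alpha+\beta$ by means of (1) gives
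$$[D(\xi),\operatorname{ad}y]=\operatorname{ad}(D(\xi)y),\qquad[\operatorname{ad}\xi_\alpha,\operatorname{ad}y]=\operatorname{ad}[\xi_\alpha,y].$$

(ii) Take adjoints in (1) and compare degrees.

(iii) The root lines not contained in $P$ span $\mathfrak c^*$. Indeed, their span $P'$ is nonzero. Reflections whose root line lies in $P$ preserve $P$ and permute the root lines, so they preserve $P'$. The other reflections have their root lines in $P'$, so they preserve it too. Irreducibility gives $P'=\mathfrak c^*$.

Take $a\in\ker P$ generic, and let $n\in\mathfrak c$ be a nonzero vector orthogonal to $\ker\ell$. By the preceding paragraph, the diagonal operator $A^a_n$ is nonzero. The polar representation $(G_\ell,N_\ell)$ has a single factor, $\mathcal U(\mathfrak g_\ell)n\subset N_a$. By Proposition 2.3(ii), $A^a$ is injective on it.

Suppose $x=\xi_\alpha\neq0$. Then $\xi n\neq0$, so $A^a_{\xi n}\neq0$. By (2), $[\xi_{\alpha'},L^P]\neq0$ for some nonzero $\alpha'\in\ell$. Applying a suitable $\tau_t$ gives $[x,L^P]\neq0$.

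(iv) If $x\in L_\alpha$ is orthogonal to all these brackets, then (ii) gives $[y^\dagger,x]=0$ for all homogeneous $y\in L^P$. So $x=0$ by (iii). ∎

## 4. Completing the bracket

Let $L_0$ be the Lie algebra of degree-preserving operators on $L^\times$ that are derivations of the partial bracket. For $b\in\mathfrak c$, it contains the operator $h_b$ that acts on $L_\alpha$ by $\alpha(b)$. Put $L=L_0\oplus L^\times$. For a subspace $P$, put $L[P]=\bigoplus_{\alpha\in P}L_\alpha$, including $L_0$. For $X\in L_0$, we write $\operatorname{ad}X$ for the operator $X$ itself.

**Proposition 4.1.** *The partial bracket extends canonically to a $\mathfrak c^*$-graded Lie algebra structure on $L$, in which $L_0$ acts on $L^\times$ in the given way.*

*Proof.* Fix a root line $\ell$. Let $\mathcal D_\ell$ be the span of the homogeneous operators on $L^\ell$, of degree in $\ell$, that satisfy (3) whenever the degrees of $y,z$ are independent modulo $\ell$. It is a Lie algebra under the commutator. It contains the operators $D(\xi)$ and $\operatorname{ad}\xi_\alpha$ of Lemma 3.1(i).

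For $X\in\mathcal D_\ell$, a plane $P\supset\ell$, and $y$ of degree in $P\setminus\ell$, equation (3) says that
$$[X,\operatorname{ad}y]=\operatorname{ad}(Xy)\quad\text{on }L^P.\tag{4}$$
In particular, if $y,z$ have independent degrees in a plane $P$, then
$$[\operatorname{ad}y,\operatorname{ad}z]=\operatorname{ad}[y,z]\quad\text{on }L^P.\tag{5}$$

*Step 1. If a homogeneous $X\in\mathcal D_\ell$ vanishes on $L^P$ for one plane $P\supset\ell$, then $X=0$.*

For $y$ of degree in $P\setminus\ell$, (4) shows that $\operatorname{ad}(Xy)$ vanishes on $L^P$. So $Xy=0$ by Lemma 3.1(iii).

*Step 2. Let $X\in\mathcal D_\ell$ have degree $\lambda$, and let $x\in L_\alpha$ with $0\ne\alpha\in\ell$ and $\lambda+\alpha\neq0$. Then there is a unique $x'\in L_{\lambda+\alpha}$ with $[X,\operatorname{ad}x]=\operatorname{ad}x'$ in $\mathcal D_\ell$.*

Uniqueness follows from Lemma 3.1(iii). By Lemma 3.1(iv), we may assume $x=[y,z]$, where $y,z$ have degrees in $P\setminus\ell$ for some plane $P\supset\ell$. Put
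$$x'=[Xy,z]+[y,Xz].$$
Both brackets are defined: in each, the two degrees lie outside $\ell$ and their sum is a nonzero element of $\ell$. By (4) and (5), $[X,\operatorname{ad}x]-\operatorname{ad}x'$ vanishes on $L^P$. By Step 1 it is zero.

*Step 3. Restriction is an isomorphism from $L_0$ onto the degree-zero part of $\mathcal D_\ell$.*

It is injective by Lemma 3.1(iv). Given $X\in\mathcal D_\ell$ of degree zero, extend it to $L^\times$ by $Xx=x'$, with $x'$ as in Step 2. We check (3) for $y,z$ whose degrees span a plane $P$.

If $\ell\not\subset P$, then (3) holds by the definition of $\mathcal D_\ell$. If $\ell\subset P$, then (4) now holds for elements of every nonzero degree in $P$. Together with (5), it shows that the two sides of (3) have the same action on $L^P$. They are equal by Lemma 3.1(iii).

*Step 4. The full bracket.*

By Steps 2 and 3, the injective map $\operatorname{ad}:L[\ell]\to\mathcal D_\ell$ has a subalgebra as its image. Use it to define the bracket on $L[\ell]$. Brackets involving $L_0$ are then given by its action on $L^\times$ and its own commutator, so they do not depend on $\ell$. The bracket is now defined on all of $L$.

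For each plane $P$, the map $\operatorname{ad}:L[P]\to\operatorname{End}(L^P)$ preserves brackets, by (5) and the construction. It is injective by Lemma 3.1(iii) and (iv). So the Jacobi identity holds for any three elements whose degrees lie in a plane. For three independent degrees, it is Lemma 3.1(i). ∎

Since the construction is canonical, each $\tau_t$ extends to an automorphism of $L$. Let $I$ be the subalgebra of $L$ generated by $L^\times$. It is an ideal.

**Proposition 4.2.** *Each element of $I$ commutes with $L_\beta$ for all but finitely many $\beta$. The Lie algebra $I$ is a direct sum of finite-dimensional simple ideals.*

*Proof.* Let $x\in L_\alpha$ with $0\neq\alpha\in\ell$. If $\beta\notin\ell$ and $[x,L_\beta]\neq0$, then $\beta$ and $\alpha+\beta$ lie on two distinct root lines, and these two lines determine $\beta$. So such $\beta$ form a finite set $Y$.

The set $Y'$ of points of $Y+\ell$ that lie on root lines is also finite. If $\beta\in\ell$ and $[x,L_\beta]\ne0$, then some element of $L_\beta$ fails to commute with $x$ as an operator on $L^\ell$. This forces $\beta\in Y'-Y'$. So the first assertion holds for $x$.

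Since also $[x,L_0]\subset L_\alpha$, the centralizer of $x$ has finite codimension in $L$. Both properties pass to sums and brackets, hence to all elements of $I$.

Now let $x\in I$ be homogeneous, and let $y_1,\dots,y_k$ span a complement to its centralizer in $I$. By the Poincaré–Birkhoff–Witt theorem, the graded ideal $\mathfrak a$ of $I$ generated by $x$ lies in $\mathbb Cx+\sum_i[y_i,I]$. Hence $\mathfrak a$ is finite-dimensional.

Suppose $\mathfrak a$ is not semisimple. Let $\mathfrak b$ be the last nonzero term of the derived series of its radical. It is stable under all derivations of $\mathfrak a$, in particular under $I$ and the $h_b$. So $\mathfrak b$ is a graded abelian ideal of $I$. As $L_0$ acts faithfully on $L^\times$, the ideal $\mathfrak b$ contains an element $y\neq0$ of some degree $\beta\neq0$. Then $[y,[y,y^\dagger]]=0$.

By Lemma 3.1(iii), there is $a\in\ker\beta$ such that $X=\operatorname{ad}y|_{L(a)}$ is nonzero. By Lemma 3.1(ii), $[X,[X,X^\dagger]]=0$. Hence $\operatorname{tr}([X,X^\dagger]^2)=0$, and $X$ is normal. But $X$ has nonzero degree, so it is nilpotent. This is a contradiction.

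Thus $I$ is a sum of finite-dimensional semisimple ideals, and therefore a direct sum of simple ones. ∎

## 5. Proof of Theorem A

By Lemma 3.1(iv), $L^P$ generates $I$ for every proper subspace $P$. This gives a uniqueness principle.

> **(U)** For any proper subspace $P\subset\mathfrak c^*$, a derivation of $I$ is determined by its restrictions to the spaces $L(a)$ with $a\in\ker P$.

### The action of $\mathfrak g$

For $\xi\in\mathfrak g_\ell$, regard $D(\xi)$ as an element of $L_0$, by Step 3 above. Put
$$\rho(\xi)=\operatorname{ad}D(\xi)+\sum_{0\neq\alpha\in\ell}\operatorname{ad}\xi_\alpha .$$
By Proposition 4.2, the sum is finite on each element of $I$. So $\rho(\xi)$ is a derivation of $I$. By (1), it acts as $\xi$ on $L(a)$ for $a\in\ker\ell$.

Apply (U) to subspaces spanned by one or two root lines. It shows first that $\rho|_{\mathfrak m}$ is independent of $\ell$, so that $\rho$ extends linearly to $\mathfrak g$. It then shows that $\rho:\mathfrak g\to\operatorname{Der}I$ is a homomorphism.

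### The map on $V$

We define a linear map $\Phi:V\to\operatorname{Der}I$ on the summands of $V=\mathfrak c\oplus\bigoplus E_\ell\oplus U$, in such a way that
$$\Phi(x)|_{L(a)}=A^a_x\qquad\text{whenever }x\in N_a.\tag{6}$$

For $b\in\mathfrak c$, put $\Phi(b)=\operatorname{ad}h_b$.

For $x\in E_\ell$, write $x=\xi b$ with $\xi\in\mathfrak g_\ell$ and $b\in\mathfrak c$, and put $\Phi(x)=[\rho(\xi),\Phi(b)]$. This satisfies (6). By (U), it depends only on $x$, and does so linearly.

For $u\in U$, note that $\mathfrak g_\ell u\subset N_\ell\cap\mathfrak c^\perp=E_\ell\oplus U$ and $\mathfrak mu\subset U$. Define a degree-preserving operator $X_u$ on $L^\times$ by
$$X_u\xi_\alpha=\iota_\alpha^{-1}\operatorname{pr}_{E_\ell}(\xi u)\qquad(\xi\in\mathfrak g_\ell,\ 0\ne\alpha\in\ell).$$
It agrees with $A^a_u$ on every $L(a)$.

To see that $X_u\in L_0$, choose $b\in\mathfrak c$ with $\alpha(b)=1$. Write $\xi u=\zeta b+u'$ with $\zeta\in\mathfrak g_\ell$ and $u'\in U$, so that $\zeta_\alpha=X_u\xi_\alpha$. For $a\in\ker\ell$ we have
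$$[\xi,A^a_u]=A^a_{\zeta b}+A^a_{u'}.$$
By (1) and (2), the component of degree $\alpha$ of this equation is $[\operatorname{ad}\xi_\alpha,X_u]=-\operatorname{ad}\zeta_\alpha$. This holds on all of $L^\ell$, and it is the required derivation rule. Put $\Phi(u)=\operatorname{ad}X_u$.

Let $P$ be spanned by one or two root lines. For $\xi\in\mathfrak g_P$ and $x\in N_P$, (6) and (U) give $[\rho(\xi),\Phi(x)]=\Phi(\xi x)$. By linearity, $\Phi$ is $\mathfrak g$-equivariant.

The map $\tau_t:L(a)\to L(ta)$ is multiplication by $t$ on $\mathfrak ga$, and $A^{ta}_x=t^{-1}A^a_x$. So (U) also gives
$$\tau_t\rho(\xi)\tau_t^{-1}=\rho(\xi),\qquad\tau_t\Phi(x)\tau_t^{-1}=t\,\Phi(x).\tag{7}$$

### The graded Lie algebra

Choose a simple ideal $\mathfrak s$ of $I$. Since $\mathfrak s=[\mathfrak s,\mathfrak s]$, every derivation of $I$ preserves $\mathfrak s$. In particular $\mathfrak s$ is $\mathfrak c^*$-graded. Its set of nonzero degrees is finite and nonempty. Hence
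$$\Gamma=\{t\in\mathbb C^\times:\tau_t\mathfrak s=\mathfrak s\}$$
is finite, say of order $m$. Define a $\mathbb Z/m$-grading by
$$\mathfrak s_j=\{x\in\mathfrak s:\ \tau_tx=t^jx\text{ for all }t\in\Gamma\}.$$

Restrict $\rho(\xi)$ and $\Phi(x)$ to $\mathfrak s$, and identify $\operatorname{Der}\mathfrak s$ with $\mathfrak s$. By (7), we obtain a homomorphism $\rho:\mathfrak g\to\mathfrak s_0$ and an equivariant map $\Phi:V\to\mathfrak s_1$. The space $\Phi(\mathfrak c)$ is nonzero and consists of commuting semisimple elements. They also commute with $\mathfrak z=\mathfrak s\cap L_0$.

We claim that
$$\mathfrak s_0=\rho(\mathfrak g)+(\mathfrak z\cap\mathfrak s_0).\tag{8}$$
Modulo $\mathfrak z$, the space $\mathfrak s_0$ is spanned by the sums $\sum_{t\in\Gamma}\tau_tx$ with $x\in\mathfrak s\cap L_\alpha$ and $\alpha\neq0$. Write $x=\xi_\alpha$ with $\xi\in\mathfrak g_{\mathbb C\alpha}$. For $t\notin\Gamma$, the element $\xi_{\alpha/t}=\tau_tx$ lies in a different simple ideal, so it commutes with $\mathfrak s$. Therefore $\rho(\xi)\equiv\sum_{t\in\Gamma}\tau_tx$ modulo $\mathfrak z$. This proves (8).

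### The orbits

Let $V_1$ be the submodule generated by $\mathfrak c$. By Proposition 2.3(ii), applied with $F=\mathfrak s$, the map $\Phi$ is injective on $V_1$. So $\Phi(Gb)$ is closed for each $b\in\mathfrak c$. It is contained in $S_0\Phi(b)$, and is open there by (8). Hence
$$\Phi(Gb)=S_0\Phi(b).\tag{9}$$
In particular, $Y=\Phi(V_1)$ is $S_0$-stable. We show that $Y=\mathfrak s_1$.

Take $0\neq x\in\Phi(\mathfrak c)$ and put $\mathfrak n=[x,\mathfrak s]$. The operator $\operatorname{ad}x$ is bijective on $\mathfrak n$ and raises the cyclic degree by one. Also $\mathfrak n\cap\mathfrak s_1=[x,\mathfrak s_0]\subset Y$. So the subalgebra generated by $Y$ contains $\mathfrak n$. The subalgebra generated by $\mathfrak n$ is an ideal, since it is normalized by $\mathfrak n$ and by $\ker\operatorname{ad}x$. Thus $Y$ generates $\mathfrak s$.

Suppose $w\in\mathfrak s_{-1}$ is orthogonal to $Y$ for the Killing form. Then $[w,Y]\subset\mathfrak s_0$ is orthogonal to $\mathfrak s_0$, and so vanishes. Hence $w$ is central, and $w=0$. This proves $Y=\mathfrak s_1$.

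Consequently $V=V_1\oplus\ker\Phi$, with $V_1\cong\mathfrak s_1$. Since $\mathfrak s_1$ generates $\mathfrak s$, the group $S_0$ acts faithfully on $\mathfrak s_1$. So the action of $G$ on $V_1$ defines a homomorphism $G\to S_0$.

By (DK2) and (9), every closed $G$-orbit is a closed $S_0$-orbit. Conversely, a closed $S_0$-orbit contains a closed $G$-orbit, and therefore equals it. This proves Theorem A. ∎

## 6. Proof of Theorem C

The space $\mathfrak c^\vee\subset V^*$ is the annihilator of $\mathfrak g\mathfrak c\oplus U$. By [BLLT, §3], it is a Cartan subspace of $V^*$ with Weyl group $W$, and all orbits through $\mathfrak c\oplus\mathfrak c^\vee$ are closed.

### 6.1. Bijectivity

Call $z\in\mu^{-1}(0)$ *good* if $\overline{Gz}$ meets $\mathfrak c\oplus\mathfrak c^\vee$. Since $r$ is finite, the good points form a closed set. We show by induction on $\dim V$ that every point is good. After splitting off $V^G$, we may assume $V^G=0$.

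*First let $z=(x,y)$, with $x$ outside the null cone.* By Luna's slice theorem [Lu], we may assume that $x-a$ lies in the null cone of $N_a$ for some $0\neq a\in\mathfrak c$. The slice $(G_a^0,N_a)$ is polar, visible, and of smaller dimension.

Let $\mathfrak p$ be a $G_a$-stable complement to $\mathfrak g_a$ in $\mathfrak g$. Let $\Omega\subset N_a$ be the set where the invariant $x'\mapsto\det A^a_{x'}$ is nonzero. It contains $a$ and $x$. For $x'\in\Omega$ we have $V=\mathfrak px'\oplus N_a$. So each $y'\in N_a^*$ has a unique extension $\sigma(x',y')\in V^*$ vanishing on $\mathfrak px'$.

The map $\sigma$ is a $G_a$-equivariant morphism. Moreover $\sigma(x,y|_{N_a})=y$, and $\sigma(a,b|_{N_a})=b$ for $b\in\mathfrak c^\vee$.

The point $(x,y|_{N_a})$ lies in the zero fibre of the moment map of the slice. By induction, its $G_a^0$-orbit closure contains a point $(a',b|_{N_a})$ with $a'\in\mathfrak c$ and $b\in\mathfrak c^\vee$. The only closed orbit in $\overline{G_a^0x}$ is $\{a\}$, so $a'=a$. Applying $\sigma$ gives $(a,b)\in\overline{Gz}$. Thus $z$ is good.

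*Now let $z$ be arbitrary.* We may assume that $Gz$ is closed and $z\neq0$. Then $K=G_z$ is reductive, and $M=(V\oplus V^*)^K$ is a symplectic subspace. The group $N_G(K)/K$ has Lie algebra $\mathfrak n=(\mathfrak g/\mathfrak k)^K$, and it acts on $M$ with trivial stabilizer at $z$. The restriction $\mu|_M$ takes values in $((\mathfrak g/\mathfrak k)^*)^K=\mathfrak n^*$ and is the moment map of this action.

Hence $Z=M\cap\mu^{-1}(0)$ is smooth at $z$, and the kernel of the symplectic form on $T_zZ$ is $\mathfrak nz$. We have $z\in T_zZ$ because $Z$ is a cone. We have $z\notin\mathfrak gz$ because some homogeneous invariant of positive degree is nonzero at $z$. So no neighbourhood of $z$ in $Z$ is isotropic.

By visibility, the set $\Lambda$ of points $(x,y)\in\mu^{-1}(0)$ with $x$ in the null cone is a finite union of conormal bundles. Every smooth subvariety of $\Lambda$ is therefore isotropic. So $z$ is a limit of points of $Z\setminus\Lambda$. These are good by the first case, and hence $z$ is good. This proves (a).

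### 6.2. Reduction of (b) to classical types

Let $R=\mathbb C[\mathfrak c\oplus\mathfrak c^\vee]^W$, and let $B\subset R$ be the image of restriction. It is a graded Poisson subalgebra containing $\mathbb C[\mathfrak c]^W$ and $\mathbb C[\mathfrak c^\vee]^W$. We must show $B=R$.

By Proposition 2.3, it suffices to treat each factor separately. In rank one, $R$ is generated by these two subalgebras and the pairing, so $B=R$ (as in [BLLT]).

The space $\mathfrak c^\vee$ is spanned by the differentials of invariants at a generic $a\in\mathfrak c$. Indeed, these differentials vanish on $\mathfrak ga$, and they vanish on $U$ because $U$ has no nonzero $G_a^0$-fixed vector. So $\mathfrak c$, $\mathfrak c^\vee$ and $W$ are unchanged when Theorem A is used to enlarge $G$ to $S_0$. Enlarging the group can only decrease $B$. We may therefore assume $(G,V)=(S_0,\mathfrak s_1)$ with $\mathfrak s$ simple.

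For $m=1$ and $m=2$, the equality $B=R$ is the theorem of Joseph [J] and of Tevelev [Te], respectively.

Let $m\geq3$. By [V, §3.1], $\mathfrak c$ has the same centralizer as a toral subalgebra $\mathfrak t=\bigoplus_{\gcd(j,m)=1}\mathfrak t_j$, where $\mathfrak t_j\subset\mathfrak s_j$, $\mathfrak t_1=\mathfrak c$ and $\dim\mathfrak t_j=\dim\mathfrak c$. In particular, $2\dim\mathfrak c\leq\operatorname{rk}\mathfrak s$.

Under the hypotheses of (b), this excludes $D_4$. It leaves only two exceptional cases: $E_6$ with $\dim\mathfrak c=3$, and $E_8$ with $\dim\mathfrak c=4$. In both, $\mathfrak t$ is a Cartan subalgebra. So the visible representation $\mathfrak s_1$ is stable with finite generic stabilizer. For such representations $r$ is an isomorphism by the main theorem of [BLLT], and hence $B=R$.

### 6.3. Classical types with $m\geq3$

The use of Poisson brackets below follows an idea of Wallach [Wa]. Let $n=\dim\mathfrak c\geq2$, let $\theta$ be the grading automorphism, and let $F$ be the standard module. There are three cases.

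1. $\mathfrak s=\mathfrak{sl}(F)$ and $\theta=\operatorname{Ad}g$.
2. $\mathfrak s=\mathfrak{so}(F)$ or $\mathfrak{sp}(F)$, and $\theta=\operatorname{Ad}g$ for an isometry $g$.
3. $\mathfrak s=\mathfrak{sl}(F)$ and $(\theta(x)u,u')=-(u,xu')$ for a nondegenerate bilinear form. Define $g$ by $(u',u)=(u,gu')$. Then $g$ is an isometry and $\theta^2=\operatorname{Ad}g^{-1}$.

In each case $g$ is semisimple; write $F_\lambda$ for its eigenspaces. Let $H$ be the group of automorphisms of $F$ that commute with $g$ and preserve the form, if there is one. It is a product of general linear groups and, in cases 2 and 3, the orthogonal or symplectic groups of $F_1$ and $F_{-1}$. Its identity component maps onto $S_0$.

**The Cartan subspace.** Choose a Hermitian product on $F$ with $\mathfrak s_j^\dagger=\mathfrak s_{-j}$, and identify $V^*$ with $\mathfrak s_{-1}$. By (DK1) we may assume $[\mathfrak c,\mathfrak c^\dagger]=0$ and $\mathfrak c^\vee=\mathfrak c^\dagger$. So $\mathfrak c$ consists of commuting normal matrices.

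In each case $xyz+zyx\in\mathfrak s_1$ for $x,z\in\mathfrak s_1$ and $y\in\mathfrak s_{-1}$. The space $\mathfrak c$ is a maximal commutative subspace of semisimple elements of $\mathfrak s_1$ [V], so $\mathfrak c\mathfrak c^\dagger\mathfrak c\subset\mathfrak c$. Decomposing by the minimal idempotents of the algebra spanned by $\mathfrak c\mathfrak c^\dagger$, we find a basis $e_1,\dots,e_n$ of $\mathfrak c$ such that the $e_ie_i^\dagger$ are mutually orthogonal projections.

Put $F^i=e_iF$ and $F^0=\bigcap\ker e_i$. These *blocks* are $g$-stable. They are mutually orthogonal for the bilinear form, since each $e_i$ is proportional to its transpose.

The group $W^+=N_H(\mathfrak c)/Z_H(\mathfrak c)$ permutes the lines $\mathbb Ce_i$. So $W$ is an irreducible monomial reflection group. After multiplying the $e_i$ by unit scalars, $W=G(d,p,n)$ for some $p\mid d$.

An element of $H$ acting diagonally on $\mathfrak c$ preserves each block, and it remains in $H$ if it is replaced by the identity on some blocks. Hence $W^+=G(d',1,n)$ with $d\mid d'$. The quotient $W^+/W$ is a subquotient of $H/H^0$, so it is abelian of exponent at most two. This forces $d'=d$ and $p\leq2$.

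**Power sums.** Use coordinates $x=\sum x_ie_i$ and $y=\sum y_ie_i^\dagger$. The ring $R^+$ of $W^+$-invariants is generated by the sums
$$p_{a,b}=\sum_ix_i^ay_i^b,\qquad a\equiv b\pmod d.$$
Those with $a=0$ or $b=0$ lie in $B$. So does $p_{j,j}$, which is proportional to the restriction of $\operatorname{tr}((xy)^j)$. For $a\ne b$, the bracket $\{p_{2,2},p_{a,b}\}$ is a nonzero multiple of $p_{a+1,b+1}$. Thus $R^+\subset B$. This settles the case $p=1$.

**The case $p=2$.** Write $d=2k$. Let $\mathcal A$ and $\mathcal M$ be the spans of the monomials $X^aY^b$ with $a-b\equiv0$ and $a-b\equiv k\pmod d$, respectively. In terms of symmetric tensors,
$$R^+=S^n\mathcal A,\qquad R=R^+\oplus S^n\mathcal M.$$
We first find an element $w^n\in B\cap S^n\mathcal M$, where $w=X^k+tY^k$ and $t\neq0$.

Let $f\in\mathbb C[V]^{H^0}$ restrict to $(x_1\cdots x_n)^k$. Since $H=H^0N_H(\mathfrak c)$, it is an $H$-semi-invariant with a nontrivial character $\chi$. Every $\chi$-semi-invariant on $V$ is divisible by $f$, as one sees by restricting to $\mathfrak c$. We have $\chi=\det|_{F'}$, where $F'$ is one of $F_1$, $F_{-1}$, $F_1\oplus F_{-1}$, and the form is symmetric on $F'$.

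Consider the skew forms on $F'$ obtained by antisymmetrizing
$$(u,u')\longmapsto(\pi u,x^l\pi'u'),$$
where $l\geq1$ and $\pi,\pi'$ are eigenprojections of $g$. By the first fundamental theorem for the classical groups, the $\chi$-semi-invariants are generated over the $H$-invariants by polarized Pfaffians of these forms. Indeed, in a complete contraction the closed paths give $H$-invariants, and the other paths join the determinant slots in pairs.

As $f$ has minimal degree, one of these polarized Pfaffians is a nonzero multiple of $f$. So a suitable linear combination $\beta(x)$ of the skew forms has Pfaffian equal to a nonzero multiple of $f$ plus terms of higher degree. Construct $\beta'(y)$ in the same way for $V^*$.

The function $\operatorname{Pf}(\beta(x)+\beta'(y))$ is a $\chi$-semi-invariant, so it is $H^0$-invariant. On $\mathfrak c\oplus\mathfrak c^\vee$ the form $\beta(x)+\beta'(y)$ is block diagonal, so its Pfaffian is a product $\prod_i\Psi_i(x_i,y_i)$. Semi-invariance gives $\Psi_i\in\mathcal M$. Thus
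$$\Psi_i=a_iX^k+b_iY^k+\text{terms of higher degree}.$$
Setting $y=0$ or $x=0$ shows that all $a_i$ and $b_i$ are nonzero. The lowest homogeneous part $\prod_i(a_ix_i^k+b_iy_i^k)$ lies in $B$. Being symmetric, it is a nonzero multiple of $w^n$ for some $w$ of the required form.

Next,
$$\mathcal M=\mathcal Aw+\{\mathcal A,w\}.\tag{10}$$
Indeed, the elements $(XY)^jw$ and $\{(XY)^{j+1},w\}$ span $(XY)^jX^k$ and $(XY)^jY^k$. The products $X^{dl}(XY)^jw$ and $Y^{dl}(XY)^jw$ then give all other monomials of $\mathcal M$, by induction on $l$.

Let $\phi\in\mathcal A$, and let $T$ be the operator on $\mathcal M$ given by multiplication or by bracket with $\phi$. The derivation extension of $T$ to $S^n\mathcal M$ is multiplication or bracket with $\sum_i\phi(x_i,y_i)\in B$. So it preserves $B\cap S^n\mathcal M$.

Let $\mathcal M_j\subset S^n\mathcal M$ be the span of the products $u_1\cdots u_jw^{n-j}$ with $u_i\in\mathcal M$. For $j<n$,
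$$T(u_1\cdots u_jw^{n-j})\equiv(n-j)\,u_1\cdots u_j\,(Tw)\,w^{n-j-1}\pmod{\mathcal M_j}.$$
By (10), $\mathcal M_j\subset B$ implies $\mathcal M_{j+1}\subset B$. Since $\mathcal M_0=\mathbb Cw^n\subset B$, we get $S^n\mathcal M\subset B$. So $B=R$, which proves (b).

Part (b) says that $r$ is a closed immersion. If $V$ is also visible, part (a) says that $r$ is onto a reduced scheme. It is then an isomorphism. ∎

**Remark.** Bellamy, Levasseur, Nevins and Stafford [BLNS] construct a radial parts map from the invariant differential operators $\mathcal D(V)^G$ to a spherical Cherednik algebra $A_\kappa(W)$, whose associated graded ring is $R$. They prove it surjective in several cases. On principal symbols this map is restriction to $\mathfrak c\oplus\mathfrak c^\vee$. By induction on the order, it is therefore surjective, for every twist, for all polar representations as in Theorem C(b).
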